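\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bits}{\{0,1\}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\guess}{\operatorname{guess}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\trn}[1]{\lVert #1\rVert_{\rm t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\title{\Large\bf An Optimal Round Hierarchy for Quantum Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nayak, Ta-Shma and Zuckerman showed that a function on $N$-bit inputs may
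need only $O(\log N)$ classical bits with $k+1$ messages, and yet
$\Omega(N^{1/(k+1)})$ qubits with $k$ messages. Later work on pointer
jumping raised the lower bound to $\Omega(N/(k^4\log N))$. We determine the
true size of the gap. For every $k=o(N/\log N)$ we give an explicit total
function with a deterministic $(k+1)$-message protocol of $O(k\log N)$ bits,
for which $k$ messages require $(1-o(1))N$ qubits, or $(\frac12-o(1))N$ with
prior entanglement. Thus, with one message missing, the players can do
essentially no better than to send a whole input. For constant $k$ the lower
bound is $N-O(\log N)$. The gap is optimal up to a constant factor for all
$k$, and up to a factor $1+o(1)$ for $k=N^{o(1)}$. The function is the
alternating extraction of Dziembowski and Pietrzak. Our analysis rests on
{\em average purification}, which lets the errors of successive extractions
add up even when the players are entangled.
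\end{abstract}

\section{Introduction}

Quantum messages can stand in for other resources. They can replace
exponentially many classical bits~\cite{Raz99}, and in interactive proofs
they can replace all but three messages of a long conversation~\cite{KW00}.
In communication complexity, however, they are no substitute for
interaction. Nayak, Ta-Shma and Zuckerman~\cite{NTZ00} exhibited, for each
constant $k$, a function that costs $O(\log N)$ bits with $k+1$ classical
messages and $\Omega(N^{1/(k+1)})$ qubits with $k$ quantum messages.

The strongest hierarchies proved since then come from pointer jumping on $n$
vertices, where $N=\Theta(n\log n)$ and the natural protocol costs
$O(k\log n)$. Up to an additive term $O(k\log n)$, the known quantum lower
bounds are $n/2^{O(k)}$, due to Klauck, Nayak, Ta-Shma and
Zuckerman~\cite{KNTZ07} (see also~\cite{Kla00}), and $\Omega(n/k^4)$, due to
Jain, Radhakrishnan and Sen~\cite{JRS02}. The first allows prior
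entanglement. The second, as noted in~\cite{KNTZ07}, appears not to, and it
gives a separation only for $k$ up to about $N^{1/5}$. Both fall short of the
input length and both decay with $k$. Is this forced? Does a single message
matter less when there are many others?

We show that a single message can be worth the entire input, wherever it is
in the hierarchy. Throughout, each player holds $N$ bits, and $N$ is
sufficiently large. Either player can send an input in one message of $N$
bits, or of $\lceil N/2\rceil$ qubits with entanglement~\cite{BW92}. In the
setting of~\cite{NTZ00} we match these trivial protocols up to an additive
logarithm.

\begin{theorem}\label{thm:const}
For every constant $k\ge1$ there is an explicit total Boolean function with
a deterministic $(k+1)$-message protocol of $O(\log N)$ bits, such that
every $k$-message quantum protocol that is correct with probability at least
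$\frac12+\frac1N$ on uniform inputs exchanges $N-O(\log N)$ qubits. With
prior entanglement it exchanges $N/2-O(\log N)$ qubits.
\end{theorem}

Our main theorem lets $k$ grow. Its implied constants are absolute.

\begin{theorem}\label{thm:main}
For every $1\le k\le N$ there is an explicit total Boolean function with a
deterministic protocol of $k+1$ messages, each of
$\log N+O(\log k+\log\log N)$ bits, such that every $k$-message quantum
protocol that is correct with probability at least $2/3$ on uniform inputs
exchanges at least
\[
N-\frac{N}{\log N}-O(k\log N)
\]
qubits. With prior entanglement it exchanges at least half as many.
\end{theorem}

No function does substantially better. Write $D^k$, $Q^k$ and $Q^{*,k}$ for
the deterministic, quantum and entanglement-assisted quantum complexity with
$k$ messages. Let
\[
\Gamma(k,N)=\max_f\frac{Q^k(f)}{D^{k+1}(f)},\qquad
\Gamma^*(k,N)=\max_f\frac{Q^{*,k}(f)}{Q^{*,k+1}(f)},
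\]
where $f$ ranges over the Boolean functions on $\bits^N\times\bits^N$ for
which the denominator is not zero.

\begin{theorem}\label{thm:gap}
For all $k\ge1$ we have $\Gamma(k,N)=\Theta(1+N/(k\log N))$. If
$k=N^{o(1)}$, then both $\Gamma(k,N)$ and $\Gamma^*(k,N)$ are
\[
(1\pm o(1))\,\frac{N}{(k+1)\log N}.
\]
\end{theorem}

So the gap is unbounded exactly when $k=o(N/\log N)$. We do not determine
the leading constant when $k=N^{\Omega(1)}$. Because the lower bound is sharp
at every level, it also follows that above a small floor, monotonicity is
the only law governing how communication depends on interaction.

\begin{corollary}\label{cor:curve}
Let $c_1\ge\dots\ge c_K\ge2$ be integers with $K\log c_1=o(c_K)$. There is a
total Boolean function $f$ such that, for every $j\le K$, each of $D^j(f)$,
$Q^j(f)$ and $2Q^{*,j}(f)$ is $(1\pm o(1))c_j$.
\end{corollary}

Classical round hierarchies have also mostly been studied through pointer
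jumping~\cite{PS84,NW93,PRV01,Yeh20,MYZ25}. For that problem some loss is
unavoidable: even if the wrong player starts, it can be solved with
$O(n+k\log n)$ bits~\cite{PRV01}, and with $O((n/k+k)\log n)$ bits using
randomness~\cite{NW93}. We therefore use a different function, in which
each pointer is the seed of a randomness extractor applied to the other
player's input. This construction, {\em alternating extraction}, is due to
Dziembowski and Pietrzak~\cite{DP07}. They proved it secure against
classical protocols and derived a classical round separation from it.

The quantum case is delicate, because there is no transcript to condition
on and the players become entangled. Boddu, Jain and
Kapshikar~\cite{BJK21}, in constructing non-malleable extractors, purify the
sources and use Uhlmann's theorem to analyze one step of alternating
extraction on an entangled state. We work in the same purified picture.
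Their lemma loses a constant factor in the error at each step. This is
harmless for constantly many steps, but over $k$ steps it compounds
exponentially, as the error does in~\cite{KNTZ07}. Avidan and
Arnon~\cite{AA25} study alternating extraction under a restricted form of
quantum leakage. We are not aware of a quantum round hierarchy derived from
either work.

To make the errors add, we need a variant of the average encoding and local
transition theorems of~\cite{NTZ00}. Those theorems replace a family of
nearly equal states by their average. We instead align {\em purifications}
of the states as well as possible, and average the vectors. Define the
{\em spread\/} of positive operators $(\rho_s)_{s\in S}$ on a common space by
\begin{equation}\label{eq:spread}
\spr_s(\rho_s)=\min\Big(\sum_s\norm{a_s-\bar a}^2\Big)^{1/2},
\qquad \bar a=\frac1{|S|}\sum_s a_s,
\end{equation}
where the minimum is over purifications $a_s$ of $\rho_s$ in a common space.
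This is a standard deviation for the Bures (quantum Hellinger) distance,
which was used in round elimination in~\cite{JRS03,KNTZ07}. For a vector
$\psi\in\cA\otimes\cB$, where $\cB$ contains a register $Y$, let
$\guess(\psi)$ be the best probability of predicting the value of $Y$ by
measuring $\cA$.

\begin{theorem}[Average purification theorem]\label{thm:avg}
Let $(\psi_s)_{s\in S}$ be vectors in $\cA\otimes\cB$, and let $\delta$ be
the spread of their reduced operators on $\cB$. There are isometries
$W_s:\cA\to\cK$ and a vector $\phi\in\cK\otimes\cB$ such that
\[
\sum_s\norm{W_s\psi_s-\phi}^2=\delta^2,\qquad
\norm{\phi}^2\le\E_s\norm{\psi_s}^2,\qquad
\guess(\phi)\le\E_s\guess(\psi_s).
\]
\end{theorem}

The point is that the best approximation $\phi$ inherits the
unpredictability of $Y$ exactly. An extractor can therefore be applied to
$\phi$ itself, and the distance $\delta$ is paid only once.

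\section{Preliminaries}

Logarithms are to base $2$, Hilbert spaces have finite dimension, and $\E$
denotes a uniform average. A function is {\em explicit\/} if it can be
computed in time polynomial in $N$.

\subsection{The communication complexity model}

We use the model of Yao~\cite{Yao93}, with the conventions
of~\cite{KNTZ07}. Alice holds $x$ in a register $X$ and Bob holds $y$ in a
register $Y$. Their other qubits start in the all-zero state or, with prior
entanglement, in any pure state independent of the inputs. The players
alternate. In a turn, a player applies a unitary to his or her qubits and
hands some of them over. The length of each message is fixed in advance, in
classical protocols too, and may be zero. The recipient of the last message
obtains the answer by a measurement. The input registers are never sent and
are used only as controls, so all operations commute with the projectors
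onto values of $x$ and $y$.

The cost of a protocol is the total length of its messages. The quantities
$D^k(f)$, $Q^k(f)$ and $Q^{*,k}(f)$ are the least cost of a protocol with at
most $k$ messages, started by either player. The quantum protocols may err
with probability $1/3$ on each input. We have $Q^k(f)\le D^k(f)\le N$ and
$Q^{*,k}(f)\le\lceil N/2\rceil$.

\subsection{Purifications and the trace norm}

Vectors and positive operators need not be normalized. For
$\psi\in\cK\otimes\cH$ we write $\psi^{\cH}=\Tr_{\cK}\psi\psi^\dagger$, and
call $\psi$ a purification of $\psi^{\cH}$. Identity factors are omitted.
The trace norm is $\trn{\cdot}$ and the Hilbert--Schmidt norm is
$\norm{\cdot}_2$. The first fact below is the exact form of local
transition, and follows from the Schmidt decomposition.

\begin{fact}\label{fact:local}
If $u\in\cK\otimes\cH$ and $v\in\cK'\otimes\cH$ satisfy $u^{\cH}=v^{\cH}$,
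and $\dim\cK'\ge\dim\cK$, then $v=Wu$ for some isometry $W:\cK\to\cK'$.
\end{fact}

\begin{fact}[Powers and St{\o}rmer~\cite{PS70}]\label{fact:ps}
Positive operators satisfy
$\norm{\sqrt\rho-\sqrt\sigma}_2^2\le\trn{\rho-\sigma}$.
\end{fact}

\subsection{Guessing probability and extractors}

An {\em encoding\/} is a family $\beta=(\beta_y)_{y\in\bits^N}$ of positive
operators. Put $\bar\beta=\sum_y\beta_y$ and
$\guess(\beta)=\max\sum_y\Tr M_y\beta_y$, the maximum being over
measurements (POVMs) $\{M_y\}$. For $h:\bits^N\to\bits^m$ let
\[
\err(h,\beta)=\sum_{t\in\bits^m}
\Big\lVert\sum_{y:\,h(y)=t}\beta_y-2^{-m}\bar\beta\,\Big\rVert_{\rm t}.
\]
A map $F:\bits^N\times\bits^d\to\bits^m$ is a {\em $(\kappa,\eps)$-extractor\/}
if $\E_s\err(F(\cdot,s),\beta)\le\eps$ whenever $\Tr\bar\beta=1$ and
$\guess(\beta)\le2^{-\kappa}$. This is the usual notion of a strong
quantum-proof extractor. It is preserved when output bits are dropped. For
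{\em every\/} encoding, a $(\kappa,\eps)$-extractor satisfies
\begin{equation}\label{eq:homog}
\E_s\err(F(\cdot,s),\beta)\le\eps\Tr\bar\beta+2^{\kappa+1}\guess(\beta).
\end{equation}
Indeed, if $\guess(\beta)\le2^{-\kappa}\Tr\bar\beta$, we rescale and apply
the definition. Otherwise the second term exceeds the trivial bound
$2\Tr\bar\beta$.

Suppose $\cB$ contains an $N$-qubit register $Y$, and let $\Lambda_y$ project
onto $Y=y$. A vector $\psi\in\cA\otimes\cB$ defines the encoding
$\beta_y=(\Lambda_y\psi)^{\cA}$, and we set $\guess(\psi)=\guess(\beta)$.

\begin{fact}\label{fact:guess}
The function $\psi\mapsto\guess(\psi)$ is convex. It does not increase when
we apply an isometry or a projector to $\cA$, or project $Y$ onto a set of
values.
\end{fact}

\begin{proof}
We have $\guess(\psi)=\max_{\{M_y\}}\norm{\sum_y(\sqrt{M_y}\otimes\Lambda_y)\psi}^2$,
which is a maximum of convex functions. If $W$ is an isometry or a
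projector, then $\sum_yW^\dagger M_yW\le I$, so the operators
$W^\dagger M_yW$ can be increased to form a measurement. Projecting $Y$ only
deletes terms from $\sum_y\Tr M_y\beta_y$.
\end{proof}

\section{The average purification theorem}

The minimum in~\eqref{eq:spread} is attained. Indeed, $|S|$ purifications of
operators on $\cH$ occupy at most $|S|\dim\cH$ dimensions of the purifying
space, so we are minimizing over a compact set. The purifying space may also
be enlarged freely. We begin with four properties of the spread.

\begin{lemma}\label{lem:spread}
Let $(\rho_s)$ and $(\sigma_s)$ be families of positive operators on $\cH$.
\begin{enumerate}
\item Applying the same quantum channel to every $\rho_s$ does not increase
the spread. Applying the same isometry leaves it unchanged.
\item If $u_s,v_s\in\cK\otimes\cH$ purify $\rho_s,\sigma_s$, then
$\spr_s(\rho_s)\le\spr_s(\sigma_s)+(\sum_s\norm{u_s-v_s}^2)^{1/2}$.
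\item For every positive $\tau$, we have
$\spr_s(\rho_s)^2\le\sum_s\trn{\rho_s-\tau}$.
\item If $S=\bits$, then
$\trn{\rho_0-\rho_1}\le2\spr_s(\rho_s)\sqrt{\Tr\rho_0+\Tr\rho_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A channel is an isometry followed by a partial trace. Applying this
isometry to purifications of the inputs gives purifications of the outputs,
at the same distances from their mean. For the second assertion, note that
an isometry can be undone by a channel.

(2) By Fact~\ref{fact:local}, optimal purifications of the $\sigma_s$ can be
written as $W_sv_s$, with isometries $W_s$ acting on $\cK$. Then $W_su_s$
purifies $\rho_s$. On the space of tuples $(a_s)_s$, subtracting the mean is
an orthogonal projection. Apply it to
$(W_su_s)_s=(W_sv_s)_s+(W_s(u_s-v_s))_s$ and use the triangle inequality.

(3) View the matrix $\sqrt{\rho_s}$ as a vector $a_s$ that purifies
$\rho_s$. The mean minimizes the sum of squared distances, so
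$\sum_s\norm{a_s-\bar a}^2\le\sum_s\norm{\sqrt{\rho_s}-\sqrt\tau}_2^2$. Now
use Fact~\ref{fact:ps}.

(4) Optimal purifications have $\norm{a_0-a_1}=\sqrt2\,\spr_s(\rho_s)$. Also
\[
2(a_0a_0^\dagger-a_1a_1^\dagger)
=(a_0-a_1)(a_0+a_1)^\dagger+(a_0+a_1)(a_0-a_1)^\dagger .
\]
The partial trace does not increase the trace norm, so
$\trn{\rho_0-\rho_1}\le\norm{a_0-a_1}\,\norm{a_0+a_1}$. Finally,
$\norm{a_0+a_1}^2\le2(\Tr\rho_0+\Tr\rho_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
By Fact~\ref{fact:local}, optimal purifications of the operators
$\psi_s^{\cB}$ can be written as $W_s\psi_s$. Let $\phi=\E_sW_s\psi_s$. The
equality is the definition of spread. The two inequalities follow from the
convexity of the squared norm and from Fact~\ref{fact:guess}.
\end{proof}

We now deduce the statement used in each round. Informally, if the holder of
$\cB$ knows little about a seed $s$, and the holder of $\cA$ cannot guess
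$Y$, then the holder of $\cA$ knows little about $F(Y,s)$. The error
$\delta$ of the seed is passed on with coefficient exactly one.

\begin{theorem}\label{thm:step}
Let $F:\bits^N\times\bits^d\to\bits^m$ be a $(\kappa,\eps)$-extractor, and
let $\Lambda_{s,t}$ project $Y$ onto $\{y:F(y,s)=t\}$. Let
$(\psi_s)_{s\in\bits^d}$ be vectors in $\cA\otimes\cB$, and put
$\delta=\spr_s(\psi_s^{\cB})$. Then
\[
\Big(\sum_s\spr_t\big((\Lambda_{s,t}\psi_s)^{\cA}\big)^2\Big)^{1/2}
\le\delta+\Big(\eps\sum_s\norm{\psi_s}^2
+2^{\kappa+1}\sum_s\guess(\psi_s)\Big)^{1/2}.
\]
\end{theorem}

\begin{proof}
Take $W_s$ and $\phi$ from Theorem~\ref{thm:avg}, and fix $s$. The isometry
$W_s$ commutes with $\Lambda_{s,t}$. By parts (1) and (2) of
Lemma~\ref{lem:spread}, now with $\cB$ as the purifying space,
\[
\spr_t\big((\Lambda_{s,t}\psi_s)^{\cA}\big)
=\spr_t\big((\Lambda_{s,t}W_s\psi_s)^{\cK}\big)
\le\spr_t\big((\Lambda_{s,t}\phi)^{\cK}\big)+\norm{W_s\psi_s-\phi}.
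\]
Here we used that the $\Lambda_{s,t}$, for fixed $s$, are orthogonal
projectors summing to the identity. The last term has $\ell_2$ norm $\delta$
over $s$.

It remains to bound the $\ell_2$ norm of the other term. Let
$\beta_y=(\Lambda_y\phi)^{\cK}$. This encoding does not depend on $s$, and
$(\Lambda_{s,t}\phi)^{\cK}=\sum_{y:F(y,s)=t}\beta_y$. By
Lemma~\ref{lem:spread}(3) with $\tau=2^{-m}\bar\beta$, and
by~\eqref{eq:homog},
\[
\sum_s\spr_t\big((\Lambda_{s,t}\phi)^{\cK}\big)^2
\le\sum_s\err(F(\cdot,s),\beta)
\le2^d\big(\eps\norm{\phi}^2+2^{\kappa+1}\guess(\phi)\big).
\]
The two inequalities of Theorem~\ref{thm:avg} finish the proof.
\end{proof}

\section{Extractors with short seeds}

We need two extractors. Both are known constructions with parameters chosen
for our purpose, and we claim no novelty for this section. We include the
proofs so that the parameters can be checked. The starting point is the
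leftover hash lemma for almost universal families~\cite{TSSR11}; for the
one-bit case see also~\cite{KT08}.

\begin{lemma}\label{lem:hash}
Let $h_v:\bits^N\to\bits^m$ be functions such that
$\Pr_v[h_v(y)=h_v(y')]\le2^{-m}(1+\eta)$ for all $y\ne y'$. Then every
encoding $\beta$ satisfies
\[
\E_v\err(h_v,\beta)\le\sqrt{\Tr\bar\beta}\,
\sqrt{\eta\Tr\bar\beta+2^m\guess(\beta)}.
\]
\end{lemma}

\begin{proof}
Work on the support of $\bar\beta$, and write
$\tilde Z=\bar\beta^{-1/4}Z\bar\beta^{-1/4}$. H\"older's inequality gives
$\trn{Z}\le(\Tr\bar\beta)^{1/2}\norm{\tilde Z}_2$. Let
$Z_{v,t}=\sum_{y:h_v(y)=t}\beta_y-2^{-m}\bar\beta$. The numbers
$\Tr\tilde\beta_y\tilde\beta_{y'}$ are nonnegative and sum to
$\Tr\bar\beta$. Hence
\[
\E_v\sum_t\norm{\tilde Z_{v,t}}_2^2
=\sum_{y,y'}\big(\Pr_v[h_v(y)=h_v(y')]-2^{-m}\big)\Tr\tilde\beta_y\tilde\beta_{y'}
\le\sum_y\Tr\tilde\beta_y^2+2^{-m}\eta\Tr\bar\beta.
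\]
The operators $\bar\beta^{-1/2}\beta_y\bar\beta^{-1/2}$ form a measurement,
so $\sum_y\Tr\tilde\beta_y^2\le\guess(\beta)$. Apply Cauchy--Schwarz over $v$
and $t$.
\end{proof}

The first extractor needs very little entropy, but its seed is longer than
its output.

\begin{lemma}\label{lem:ext1}
For $m\ge1$ and $0<\eps<1$ there is an $(m+\log(2/\eps^2),\eps)$-extractor
with output length $m$ and seed length $2m+2\lceil\log(2N/\eps^2)\rceil$,
computable in time polynomial in $N$ and the seed length.
\end{lemma}

\begin{proof}
Let $e=m+\lceil\log(2N/\eps^2)\rceil$, and let $p_y$ be the polynomial over
$\mathbb F_{2^e}$ whose coefficients are the bits of $y$. The seed is a pair
$(u,w)$ of field elements, and the output is the first $m$ bits of
$w\,p_y(u)$. Two distinct inputs collide with probability at most
$N2^{-e}+2^{-m}\le2^{-m}(1+\eps^2/2)$. Apply Lemma~\ref{lem:hash}.
\end{proof}

The second is Trevisan's extractor~\cite{Tre01} with the weak designs of
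Raz, Reingold and Vadhan~\cite{RRV02}. Its quantum analysis is that of De,
Portmann, Vidick and Renner~\cite{DPVR12}. We have much entropy and need few
output bits. The sets of the design can therefore overlap almost completely,
which keeps the seed close to $\log N$.

\begin{lemma}\label{lem:ext2}
For $1\le R\le\sqrt N$ and $N^{-5}\le\eps\le1/2$ there is an explicit
$(N/R+O(\log N),\eps)$-extractor whose seed and output have the same length
\[
b=\log N+O\big(\log(R/\eps)+\log\log N\big).
\]
\end{lemma}

\begin{proof}
Put $m=\lceil\log^2N\rceil$ and $\eta=\eps^2/(2m^2)$. One can construct, in
time polynomial in $N/\eta$, a binary linear code of dimension $N$ and
length $n_0\le N\eta^{-O(1)}$ in which distinct codewords agree on at most a
$\frac12+\frac\eta4$ fraction of the positions~\cite{NN93,ABNNR92}. Repeat
each codeword cyclically up to length $2^\ell$, the least power of two that
is at least $4n_0/\eta$. The resulting code $C$ has agreement at most
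$(1+\eta)/2$. Moreover $\log N\le\ell\le\log N+O(\log(1/\eta))=O(\log N)$.

\smallskip\noindent{\em The design.}
We construct sets $T_1,\dots,T_m\subseteq[b]$ of size $\ell$ such that
\begin{equation}\label{eq:design}
\sum_{j<i}2^{|T_i\cap T_j|}\le N/R\qquad\text{for all }i.
\end{equation}
Split $[b]$ into $\ell-a$ common points and $a$ groups of $g$ points each,
so that $b=\ell+(g-1)a$. Each set consists of the common points and one
point from every group. If $T_i$ is chosen at random, the expectation of the
sum in~\eqref{eq:design} is at most $m2^{\ell-a}(1+1/g)^a$. The method of
conditional expectations finds, in polynomial time, a choice that is at
least as good. Let
$\Delta=\lceil\ell+\log(mR/N)\rceil=O(\log(mR/\eps))$.
\begin{itemize}
\item If $3\Delta\le\ell$, take $g=2$ and $a=3\Delta$. The bound is
$m2^\ell(3/4)^{3\Delta}\le m2^{\ell-\Delta}\le N/R$.
\item Otherwise take $a=\ell$ and $g=\lceil6\ell/\log N\rceil=O(1)$. The
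bound is at most $me^{\ell/g}\le mN^{1/4}\le N/R$.
\end{itemize}
In both cases $b=\ell+O(\Delta)$, as claimed. In particular
$b=O(\log N)\le m$.

\smallskip\noindent{\em The extractor.}
On seed $v\in\bits^b$, the $i$th output bit is the bit of $C(y)$ at position
$v|_{T_i}\in\bits^\ell$. We show that all $m$ bits have error at most
$\eps$, and then keep the first $b$. Let $\kappa=N/R+1+\log(1/\eta)$, and
let $\Tr\bar\beta=1$ and $\guess(\beta)\le2^{-\kappa}$. For a string $p$, let
$\beta_{v,p}$ be the sum of $\beta_y$ over those $y$ whose output on seed $v$
begins with $p$. By telescoping, the error on seed $v$ is at most
$\sum_{i=1}^m e_i(v)$, where
\[
e_i(v)=\sum_{p\in\bits^{i-1}}\sum_{c\in\bits}
\trn{\beta_{v,pc}-\tfrac12\beta_{v,p}}.
\]
Fix $i$ and the bits of $v$ outside $T_i$, and write $u=v|_{T_i}$. As a
function of $u$, output bit $j<i$ depends on only $|T_i\cap T_j|$ bits. By
\eqref{eq:design}, the truth tables of all these functions form a string
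$z(y)$ of at most $N/R$ bits. Let $\beta^z$ be the encoding that keeps
$\beta_y$ if $z(y)=z$ and is zero elsewhere, and let $h_u(y)=C(y)_u$. The
pair $(z(y),u)$ determines the prefix $p$. Hence
$e_i(v)\le\sum_z\err(h_u,\beta^z)$ by the triangle inequality. By
Lemma~\ref{lem:hash} for one output bit, Cauchy--Schwarz over $z$, and
$\guess(\beta^z)\le\guess(\beta)$,
\[
\E_u\,e_i(v)\le\Big(\eta+2\sum_z\guess(\beta^z)\Big)^{1/2}
\le\big(\eta+2^{N/R+1-\kappa}\big)^{1/2}=\sqrt{2\eta}=\eps/m .
\]
Average over the remaining bits of $v$ and sum over $i$.
\end{proof}

\section{The value of one message}

We first define the problem and derive Theorems~\ref{thm:const}
and~\ref{thm:main} from two lemmas. We then prove the lemmas, and finally
show that the separation is optimal.

\subsection{The communication problem and its complexity}

Fix lengths $d_1,\dots,d_r$ with $d_1\le N$, and put $d_{r+1}=1$ and
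$L=d_1+\dots+d_r$. For $1\le j\le r$ let
$F_j:\bits^N\times\bits^{d_j}\to\bits^{d_{j+1}}$ be a
$(\kappa,\eps)$-extractor. Following~\cite{DP07}, let $s_1$ be the first
$d_1$ bits of $x$, and define
\[
s_{j+1}=\begin{cases}F_j(y,s_j)&\text{if $j$ is odd,}\\
F_j(x,s_j)&\text{if $j$ is even,}\end{cases}
\qquad\qquad G_r(x,y)=s_{r+1}.
\]
If Alice starts, the players can send $s_1,\dots,s_r$ in turn, and the last
recipient then knows the answer. This takes $r$ messages and $L$ bits. As
in~\cite{NTZ00}, the heart of the matter is that $r$ messages do not help if
the other player starts. For a protocol of cost $q$, put $\lambda=q$ if it
has no prior entanglement, and $\lambda=2q$ otherwise.

\begin{theorem}\label{thm:wrong}
On uniform inputs, an $r$-message quantum protocol started by Bob computes
$G_r$ with probability at most $\frac12+r\theta$, where
$\theta=(\eps+2^{\kappa+1+L+\lambda-N})^{1/2}$.
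\end{theorem}

\begin{corollary}\label{cor:lb}
Let $r=k+1$ and $\eps=\gamma^2/(4r^2)$. A quantum protocol with at most $k$
messages that computes $G_r$ with probability at least $\frac12+\gamma$ on
uniform inputs has $\lambda\ge N-\kappa-L-\log(1/\eps)-3$.
\end{corollary}

\begin{proof}
If Alice starts, prefix an empty message from Bob. Then append messages
until there are exactly $r$. These are empty, except that one qubit may be
needed to hand the answer to the last recipient. This increases $\lambda$ by
at most $2$. Theorem~\ref{thm:wrong} now gives
$4\eps=\gamma^2/r^2\le\eps+2^{\kappa+3+L+\lambda-N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Take $r=k+1$, $\gamma=1/N$ and $\eps=\gamma^2/(4r^2)$. Choose
$F_r,F_{r-1},\dots,F_1$, in this order, from Lemma~\ref{lem:ext1}. Then
$d_j=2d_{j+1}+O(\log N)$, so $L$ and $\kappa$ are $O(2^k\log N)$. Apply
Corollary~\ref{cor:lb}.
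\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $r=k+1$, $\gamma=1/6$, $\eps=\gamma^2/(4r^2)$ and $R=\log N$. Let every
$F_j$ be the extractor of Lemma~\ref{lem:ext2}, keeping only one output bit
of $F_r$. Each message of the deterministic protocol has
$b=\log N+O(\log k+\log\log N)$ bits. Also $L=O(k\log N)$ and
$\kappa=N/\log N+O(\log N)$. Apply Corollary~\ref{cor:lb}.
\end{proof}

Taking $R=\sqrt N$ and $\gamma=1/N$ instead gives messages of $O(\log N)$
bits, and the bound $\lambda\ge N-\sqrt N-O(k\log N)$ already for advantage
$1/N$.

We turn to Theorem~\ref{thm:wrong}. Fix an $r$-message protocol started by
Bob. Run it with each of $X$ and $Y$ in the uniform superposition, and let
$\Psi_j$ be the pure state after message $j$. Let $P_j$ be the recipient of
that message, so that $s_j$ is extracted from the input of $P_j$. In
$\Psi_j$, let $\cA_j$ be the space of all qubits held by $P_j$, including the
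input register, and let $\cB_j$ be the space of the other player. The
quantity $\guess$ will refer to predicting the input register in $\cB_j$ by
measuring $\cA_j$.

Let $H_j$ be the set of all tuples $h=(s_1,\dots,s_j)$ of strings of lengths
$d_1,\dots,d_j$. The set $H_0$ contains only the empty tuple. Let $\Pi_h$
project onto the inputs that generate $h$. Each condition in $h$ concerns
only one input, so $\Pi_h$ is the product of a projector on $X$ and a
projector on $Y$. For $1\le j\le r$ define
\[
\delta_j^2=\sum_{h\in H_{j-1}}\spr_s\big((\Pi_{hs}\Psi_j)^{\cB_j}\big)^2,
\qquad
\zeta_j^2=\sum_{h\in H_j}\spr_t\big((\Pi_{ht}\Psi_j)^{\cA_j}\big)^2,
\]
where $s\in\bits^{d_j}$ and $t\in\bits^{d_{j+1}}$. Given the earlier seeds,
$\delta_j$ measures what the sender of message $j$ knows about $s_j$, and
$\zeta_j$ measures what its recipient knows about $s_{j+1}$.

The first lemma says that neither player learns too much about the other's
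input.

\begin{lemma}\label{lem:guess}
For every $j\le r$, we have $\guess(\Psi_j)\le2^{\lambda-N}$.
\end{lemma}

The second says that the protocol therefore stays one step behind the chain
of seeds.

\begin{lemma}\label{lem:induct}
We have $\delta_1=0$. Moreover, $\zeta_j\le\delta_j+\theta$ for $j\le r$, and
$\delta_{j+1}\le\zeta_j$ for $j<r$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:wrong}]
Lemma~\ref{lem:induct} gives $\zeta_r\le r\theta$. For $h\in H_r$ and
$t\in\bits$, let $\sigma_{ht}=(\Pi_{ht}\Psi_r)^{\cA_r}$ and
$p_h=\Tr\sigma_{h0}+\Tr\sigma_{h1}$. Note that $\sum_hp_h=1$. The final
measurement $\{M_0,M_1\}$ acts on $\cA_r$ and commutes with the projectors
onto inputs. Its probability of being correct on uniform inputs is therefore
\[
\sum_{h,t}\Tr M_t\sigma_{ht}
\le\frac12\sum_h\big(p_h+\trn{\sigma_{h0}-\sigma_{h1}}\big)
\le\frac12+\sum_h\sqrt{p_h}\,\spr_t(\sigma_{ht})
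\le\frac12+\zeta_r .
\]
The last two steps are Lemma~\ref{lem:spread}(4) and Cauchy--Schwarz.
\end{proof}

\subsection{Hardness of guessing the input}

The bounds in Lemma~\ref{lem:guess} are known in substance: see Nayak and
Salzman~\cite{NS06}, and, without entanglement, Yao and
Kremer~\cite{Yao93,Kre95}. We check that they hold when the guessing
player's own input is in superposition.

\begin{proof}[Proof of Lemma~\ref{lem:guess}]
Suppose $P_j$ is Alice; the other case is symmetric. Let $\rho_y$ be the
state of all her qubits when Bob's input is $y$ and $X$ is in the uniform
superposition. The encoding defined by $\Psi_j$ is $(2^{-N}\rho_y)_y$. It
suffices to find an operator $\omega$ with $\Tr\omega\le2^\lambda$ and
$\rho_y\le\omega$ for all $y$, since then
$\sum_y\Tr M_y\rho_y\le\Tr\omega$ for every measurement. We follow $\rho_y$
through the protocol. Initially it does not depend on $y$, and Bob's
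unitaries never change it.

With prior entanglement, let $\omega$ start as Alice's initial state. When
she applies a unitary or gives up a qubit, do the same to $\omega$. This
preserves the inequality and the trace. When she receives a qubit, her new
state $\rho_y'$ has marginal $\rho_y$. Averaging $\rho'_y$ over conjugation
by the four Pauli operators on that qubit gives $\rho_y\otimes I/2$, so
$\rho_y'\le2\rho_y\otimes I$. Replace $\omega$ by $2\omega\otimes I$, which
multiplies the trace by $4$. In the end $\Tr\omega\le4^q$.

Without prior entanglement, we maintain a subspace $V$, independent of $y$,
that contains the support of every $\rho_y$. Alice's initial state is pure,
so $V$ starts with dimension one. Her unitaries rotate $V$. When she
receives a qubit, replace $V$ by $V\otimes\mathbb C^2$. When she sends one,
replace $V$ by the sum of its images under $\langle0|$ and $\langle1|$ on
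that qubit. Each qubit at most doubles the dimension, so the projector
$\omega$ onto $V$ has trace at most $2^q$.
\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Lemma~\ref{lem:induct}]
In $\Psi_1$ Alice has not yet acted, so $X$ is in the uniform superposition
and is in a product state with everything else. Hence
$(\Pi_s\Psi_1)^{\cB_1}=2^{-d_1}\Psi_1^{\cB_1}$ for every $s$. A constant
family has spread zero, so $\delta_1=0$.

Next fix $j\le r$ and $h\in H_{j-1}$. Apply Theorem~\ref{thm:step} to the
extractor $F_j$ and the vectors $\psi_s=\Pi_{hs}\Psi_j\in\cA_j\otimes\cB_j$,
with the input register in $\cB_j$ playing the part of $Y$. By the
definition of $s_{j+1}$, we have $\Lambda_{s,t}\psi_s=\Pi_{hst}\Psi_j$.
Taking the $\ell_2$ norm over $h$ of the resulting inequalities gives
\[
\zeta_j\le\delta_j+\Big(\eps\sum_{h'\in H_j}\norm{\Pi_{h'}\Psi_j}^2
+2^{\kappa+1}\sum_{h'\in H_j}\guess(\Pi_{h'}\Psi_j)\Big)^{1/2}.
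\]
The first sum is $1$. The second has at most $2^L$ terms. Since $\Pi_{h'}$
is a product of projectors on the two input registers,
Fact~\ref{fact:guess} and Lemma~\ref{lem:guess} bound each term by
$2^{\lambda-N}$. Thus $\zeta_j\le\delta_j+\theta$.

Finally let $j<r$. The state $\Psi_{j+1}$ arises when $P_j$ applies a
unitary and gives up some qubits. The qubits that $P_j$ keeps form
$\cB_{j+1}$. The unitary commutes with every $\Pi_{ht}$. So one and the same
channel maps $(\Pi_{ht}\Psi_j)^{\cA_j}$ to
$(\Pi_{ht}\Psi_{j+1})^{\cB_{j+1}}$ for all $h\in H_j$ and all $t$.
Lemma~\ref{lem:spread}(1) gives $\delta_{j+1}\le\zeta_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap} and Corollary~\ref{cor:curve}}

The upper bounds on the gap use two standard devices: answering all possible
questions in advance, and teleporting without sending the correction.

\begin{lemma}\label{lem:remove}
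Let $k\ge1$, $c\ge1$ and $\mu=c/(k+1)$.
\begin{enumerate}
\item If $D^{k+1}(f)=c$, then $D^k(f)\le c+\mu2^\mu$.
\item If $Q^{*,k+1}(f)=c$, then $Q^{*,k}(f)=O(4^\mu c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An empty message can be dropped and its neighbors merged. So assume that an
optimal protocol has messages $m_1,\dots,m_{k+1}$ of lengths $b_i\ge1$.
Regard the answer as a further message $m_{k+2}$ of length $b_{k+2}=1$. We
remove one message $m_i$ with $i\le k+1$. Call its sender $P$ and its
recipient $\bar P$.

(1) Player $\bar P$ tabulates the reply $m_{i+1}$ for all $2^{b_i}$ values of
$m_i$. He attaches the table to $m_{i-1}$, or sends it as the first message
if $i=1$. Now $P$ knows both $m_i$ and $m_{i+1}$. If $i\ge k$, she can output
the answer. Otherwise she sends $m_i$ together with $m_{i+2}$, and the
protocol continues. There are at most $k$ messages, and the cost is at most
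$c+b_{i+1}2^{b_i}$. Since $b_{k+2}\le b_1$, the geometric mean of
$b_{i+1}2^{b_i}$ over $1\le i\le k+1$ is at most
$2^\mu(b_1\cdots b_{k+1})^{1/(k+1)}\le\mu2^\mu$. Choose the best $i$.

(2) Choose $i$ with $b_i\le\mu$. Run $3\cdot4^{b_i}$ independent copies of
the protocol in parallel, each with $b_i$ extra EPR pairs. In every copy,
$\bar P$ treats his halves of the pairs as $m_i$ and produces $m_{i+1}$ at
once. He attaches it to $m_{i-1}$, or sends it first if $i=1$. Then $P$
produces $m_i$ and measures it, with her halves, in the Bell basis. With
probability $4^{-b_i}$ the outcome is the one for which teleportation needs
no correction. The actions of the two players commute, so in that event the
copy is exactly in the state of the original protocol after $m_{i+1}$.

Such a copy exists except with probability $e^{-3}<1/12$. Player $P$ selects
the first one. If $i\ge k$, she obtains the answer from it. Otherwise she
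names it in her next message, and the players finish that copy alone. This
uses at most $k$ messages and $O(4^\mu c)$ qubits, and errs with probability
at most $5/12$. A majority vote over a constant number of parallel
repetitions brings the error down to $1/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For the lower bounds, take the function of Theorem~\ref{thm:main}. If $k$ is
at most a small constant times $N/\log N$, then $Q^k\ge N/2$ and
$D^{k+1}=O(k\log N)$. For larger $k$, the function $x_1\oplus y_1$ shows
that $\Gamma\ge1$. If $k=N^{o(1)}$, the messages have $b=(1+o(1))\log N$
bits. Then $D^{k+1}\le(k+1)b$, and superdense coding gives
$Q^{*,k+1}\le(k+1)\lceil b/2\rceil$. On the other hand $Q^k\ge(1-o(1))N$ and
$Q^{*,k}\ge(\frac12-o(1))N$. This gives the stated lower bounds.

For the upper bound on $\Gamma$, let $D^{k+1}(f)=(k+1)\mu$. By
Lemma~\ref{lem:remove}(1) and the trivial protocol,
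\[
\frac{Q^k(f)}{D^{k+1}(f)}\le
\min\Big\{1+\frac{2^\mu}{k+1},\ \frac{N}{(k+1)\mu}\Big\}.
\]
Use the first bound if $\mu\le\log N-2\log\log N$, and the second otherwise.
This shows $\Gamma(k,N)\le1+(1+o(1))N/((k+1)\log N)$ for every $k$.

For $\Gamma^*$, let $k=N^{o(1)}$ and $Q^{*,k+1}(f)=(k+1)\mu$. By
Lemma~\ref{lem:remove}(2) and superdense coding,
\[
\frac{Q^{*,k}(f)}{Q^{*,k+1}(f)}\le
\min\Big\{O(4^\mu),\ \frac{N+1}{2(k+1)\mu}\Big\}.
\]
If $2\mu\le\log(N/(k+1))-2\log\log N$, the first bound is
$O(N/((k+1)\log^2N))$. Otherwise $2\mu\ge(1-o(1))\log N$, and the second
bound applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curve}]
Let $f_i$ be the function of Theorem~\ref{thm:main} with $k=i$ and $N=c_i$.
Alice receives $i\in[K]$ and $x\in\bits^{c_1}$, and Bob receives
$y\in\bits^{c_1}$. The value of $f$ is $f_i$ applied to the first $c_i$ bits
of $x$ and of $y$. Fixing $i=j$ gives the lower bounds for $j$ messages.

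For the upper bounds, Alice announces $i$ in her first message. If $i<j$,
the players run the $(i+1)$-message protocol for $f_i$, which she starts. If
$i\ge j$, she includes the first $c_i\le c_j$ bits of $x$. Any remaining
messages pass the answer along. After padding, the first message has
$c_j+O(\log c_1)$ bits and each later one has $O(\log c_1)$. The total is
$(1+o(1))c_j$, and superdense coding halves it.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABNNR92} N. Alon, J. Bruck, J. Naor, M. Naor and R. Roth.
Construction of asymptotically good low-rate error-correcting codes through
pseudo-random graphs. {\em IEEE Trans. Inform. Theory} 38(2), 1992.

\bibitem{AA25} N. Avidan and R. Arnon. Quantum computational
unpredictability entropy and quantum leakage resilience. arXiv:2505.13710,
2025.

\bibitem{BW92} C. Bennett and S. Wiesner. Communication via one- and
two-particle operators on Einstein--Podolsky--Rosen states. {\em Phys. Rev.
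Lett.} 69(20), 1992.

\bibitem{BJK21} N. G. Boddu, R. Jain and U. Kapshikar. Quantum secure
non-malleable extractors. arXiv:2109.03097, 2021.

\bibitem{DPVR12} A. De, C. Portmann, T. Vidick and R. Renner. Trevisan's
extractor in the presence of quantum side information. {\em SIAM J. Comput.}
41(4), 2012.

\bibitem{DP07} S. Dziembowski and K. Pietrzak. Intrusion-resilient secret
sharing. {\em FOCS}, pages 227--237, 2007.

\bibitem{JRS02} R. Jain, J. Radhakrishnan and P. Sen. The quantum
communication complexity of the pointer chasing problem: the bit version.
{\em FSTTCS}, LNCS 2556, pages 218--229, 2002.

\bibitem{JRS03} R. Jain, J. Radhakrishnan and P. Sen. A lower bound for the
bounded round quantum communication complexity of set disjointness.
{\em FOCS}, 2003.

\bibitem{KW00} A. Kitaev and J. Watrous. Parallelization, amplification, and
exponential time simulation of quantum interactive proof systems.
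{\em STOC}, 2000.

\bibitem{Kla00} H. Klauck. On rounds in quantum communication.
arXiv:quant-ph/0004100, 2000.

\bibitem{KNTZ07} H. Klauck, A. Nayak, A. Ta-Shma and D. Zuckerman.
Interaction in quantum communication. {\em IEEE Trans. Inform. Theory}
53(6), 2007. arXiv:quant-ph/0603135.

\bibitem{KT08} R. K\"onig and B. Terhal. The bounded-storage model in the
presence of a quantum adversary. {\em IEEE Trans. Inform. Theory} 54(2),
2008.

\bibitem{Kre95} I. Kremer. {\em Quantum Communication}. Master's thesis,
Hebrew University, 1995.

\bibitem{MYZ25} X. Mao, G. Yang and J. Zhang. Gadgetless lifting beats round
elimination: improved lower bounds for pointer chasing. {\em ITCS}, 2025.

\bibitem{NN93} J. Naor and M. Naor. Small-bias probability spaces: efficient
constructions and applications. {\em SIAM J. Comput.} 22(4), 1993.

\bibitem{NS06} A. Nayak and J. Salzman. Limits on the ability of quantum
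states to convey classical messages. {\em J. ACM} 53(1), 2006.

\bibitem{NTZ00} A. Nayak, A. Ta-Shma and D. Zuckerman. Interaction in
quantum communication complexity. arXiv:quant-ph/0005106, 2000.

\bibitem{NW93} N. Nisan and A. Wigderson. Rounds in communication complexity
revisited. {\em SIAM J. Comput.} 22(1), 1993.

\bibitem{PS84} C. Papadimitriou and M. Sipser. Communication complexity.
{\em J. Comput. System Sci.} 28(2), 1984.

\bibitem{PRV01} S. Ponzio, J. Radhakrishnan and S. Venkatesh. The
communication complexity of pointer chasing. {\em J. Comput. System Sci.}
62(2), 2001.

\bibitem{PS70} R. Powers and E. St{\o}rmer. Free states of the canonical
anticommutation relations. {\em Comm. Math. Phys.} 16, 1970.

\bibitem{Raz99} R. Raz. Exponential separation of quantum and classical
communication complexity. {\em STOC}, 1999.

\bibitem{RRV02} R. Raz, O. Reingold and S. Vadhan. Extracting all the
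randomness and reducing the error in Trevisan's extractors. {\em J. Comput.
System Sci.} 65(1), 2002.

\bibitem{TSSR11} M. Tomamichel, C. Schaffner, A. Smith and R. Renner.
Leftover hashing against quantum side information. {\em IEEE Trans. Inform.
Theory} 57(8), 2011.

\bibitem{Tre01} L. Trevisan. Extractors and pseudorandom generators.
{\em J. ACM} 48(4), 2001.

\bibitem{Yao93} A. Yao. Quantum circuit complexity. {\em FOCS}, 1993.

\bibitem{Yeh20} A. Yehudayoff. Pointer chasing via triangular
discrimination. {\em Combin. Probab. Comput.} 29(4), 2020.

\end{thebibliography}

\end{document}
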